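\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathop{\mathbb{E}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}

\title{Packings with even minimum distance in polar spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $d$-code in a finite classical polar space of rank $n$ is a set of generators any two of which meet in dimension at most $n-d$. Schmidt and Wei{\ss} bounded the size of such codes by linear programming. For a fixed field and fixed even $d$, we determine when their bound has the right order of magnitude as $n$ grows: this happens in the hyperbolic polar spaces and in no others. In particular, outside the hyperbolic spaces, $(n-1)$-Steiner systems cannot even be approximated. The result comes from a density theorem for certain groups of nilpotency class at most two.
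\end{abstract}

\maketitle

\section{Introduction}

A \emph{$d$-code} in a finite graph is a set of vertices whose pairwise distances are at least $d$. In the hypercube the parity of $d$ matters little. The graph is bipartite, so for even $d$ every $(d-1)$-code contains a $d$-code of at least half its size.

The $q$-analogs of the hypercube are the dual polar graphs. The vertex set $X$ of such a graph consists of the generators (maximal totally isotropic subspaces) of a finite classical polar space of rank $n$, and the distance between $U$ and $W$ is $n-\dim(U\cap W)$. As in~\cite{SW}, the six families are denoted by ${}^2A_{2n-1}$, ${}^2A_{2n}$, $B_n$, $C_n$, $D_n$, and ${}^2D_{n+1}$. We write $\bar q$ for the order of the field, which is $q^2$ for the first two families and $q$ for the others. Only $D_n$ gives a bipartite graph.

Schmidt and Wei{\ss}~\cite[Cor.~3.4]{SW} obtained an upper bound for $d$-codes in each family. For fixed $q$ and $d$, its order of magnitude is
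\begin{equation}\label{eq:LP}
|X|\,\bar q^{\,-\lfloor (d-1)/2\rfloor n}.
\end{equation}
For odd $d$ this order is attained in ${}^2A_{2n-1}$ and $C_n$. In $D_n$ it is attained for every fixed $d$ by the codes of Delsarte and Goethals~\cite{DG}, shortened once if $n$ is even. For even $d$ in the other families, the codes obtained from additive sets of matrices~\cite{Sch18,Sch20} are exponentially smaller than~\eqref{eq:LP}. However, nonadditive codes can be larger than additive ones~\cite{CMP}, and in ${}^2A_{2n-1}$ the bound is the exact optimum of Delsarte's linear program~\cite{SW2}. We are not aware of a published bound of smaller order than~\eqref{eq:LP} for any fixed even $d$.

Our main result is the following.

\begin{theorem}\label{thm:codes}
Fix a prime power $q$ and a positive even integer $d$. If $Y$ is a $d$-code in a polar space of rank $n$ other than $D_n$, then
\[
|Y|=o\big(|X|\,\bar q^{\,-(d/2-1)n}\big)\quad\text{as $n\to\infty$}.
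\]
\end{theorem}

An $(n-1)$-Steiner system is a $2$-code that covers every totally isotropic $(n-1)$-space. By~\cite{SW} and the recent work of Xu, Feng, and Yu~\cite{XFY}, such systems exist for $n\ge5$ only in $D_n$. Theorem~\ref{thm:codes} shows that in all other families a $2$-code covers only a vanishing proportion of the $(n-1)$-spaces. Our proof gives no rate of decay, and it does not treat $d$ growing with $n$. In particular, it does not decide the cases of the conjecture in~\cite{SW} that are left open in~\cite{XFY}.

The generators opposite to a fixed one form an abelian group in $C_n$, but a nonabelian group in $B_n$ for odd $q$. We handle both at once. Let $p$ be a prime, write $\F=\F_p$, and consider two cases:
\begin{enumerate}
\item[(A)] $\varepsilon=-1$ and $S_n$ is the space of alternating $n\times n$ matrices over $\F$;
\item[(S)] $\varepsilon=1$, $p$ is odd, and $S_n$ is the space of symmetric $n\times n$ matrices over $\F$.
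\end{enumerate}
For column vectors put $x\circ y=xy^T+\varepsilon yx^T$. Let $G_n$ be the set $\F^n\times S_n$ with the group law
\[
(v,A)(y,N)=(v+y,\,A+N+y\circ v).
\]
In case (A) with $p$ odd, this is the free group of class two and exponent $p$ on $n$ generators.

\begin{theorem}\label{thm:density}
For every $\delta>0$ and all sufficiently large $n$, every subset of $G_n$ of density at least $\delta$ contains two elements $\omega$ and $\omega\,(x,0)$ with $x\ne0$.
\end{theorem}

In the abelian cases, the coloring version of Theorem~\ref{thm:density} follows from the polynomial Hales--Jewett theorem~\cite{BL}, and the case $p=2$ is a form of the problem of Gowers and Alon on clique differences~\cite{Gow,Alo,RDT}.

Linear programming cannot prove these theorems, because the graphs have negative eigenvalues that stay bounded away from zero after normalization. Our proof covers $G_n$ almost evenly by cosets of smaller groups $G_k$, chosen so that the corresponding eigenfunctions become nearly constant on them. The main step shows that a bounded function with a component in these eigenspaces correlates with a product, with a Gauss sum, with a sum over the solutions of a linear system, or with a function whose local statistics are Poisson or Gaussian.

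Several ingredients have precedents. Passing to an almost even covering by subspaces is familiar from~\cite{Pol}, and our extremal choice of a covering resembles the sated systems of~\cite{Aus}. Moments indexed by isotropic subspaces occur for stabilizer states in~\cite{GNW}. Lemma~\ref{lem:Ls} is a crude relative of the inequalities in~\cite{KMS,EKL}. The two deep results that we use are standard theorems of additive combinatorics, stated in Section~\ref{sec:reduction}.

Section~\ref{sec:fourier} connects polar spaces with $G_n$ and sets up the Fourier analysis. Section~\ref{sec:tilings} deduces both theorems from a single proposition, which is proved case by case in Section~\ref{sec:reduction}. The proofs of several lemmas are collected in the appendix.

\section{Fourier analysis on polar spaces}\label{sec:fourier}

We begin by mapping $G_n$ into the dual polar graphs, where $p$ is the characteristic.

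\begin{lemma}\label{lem:embed}
For every polar space of rank $n$ other than $D_n$ there is, in case \textup{(A)} or \textup{(S)}, a map $G_n\to X$ that sends $\omega$ and $\omega\,(x,0)$ to adjacent generators whenever $x\neq0$.
\end{lemma}

\begin{proof}
For $\omega=(v,A)$ put $B=A-vv^T$. For $C_n$ and ${}^2A_{2n-1}$, use case (S) if $p$ is odd and case (A) if $p=2$. Then $B$ is symmetric, and $\{(\xi,B\xi):\xi\in\F_{\bar q}^n\}$ is a generator for the standard alternating or skew-Hermitian form. Multiplying $\omega$ by $(x,0)$ changes $B$ by $-xx^T$.

For $B_n$, use case (A) and the generator $\{(\xi,v^T\xi,B\xi):\xi\in\F_q^n\}$ of the quadratic form $(\xi,t,\eta)\mapsto\xi^T\eta+t^2$. Now $B$ changes by $-(2v+x)x^T$, so the two generators meet in the hyperplane $x^T\xi=0$. Finally, ${}^2A_{2n}$ and ${}^2D_{n+1}$ contain ${}^2A_{2n-1}$ and $B_n$, respectively, as hyperplane sections.
\end{proof}

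Norms and inner products of functions refer to uniform probability measures. Constants denoted by $C$ or $c$ are positive and do not depend on $n$.

Put $\psi(t)=e^{2\pi it/p}$. The characters $\chi_Q$ of $S_n$ are indexed by $Q\in S_n$ in such a way that $\chi_Q(x\circ y)=\psi(x^TQy)$, and then $\chi_Q(A)=\chi_A(Q)$. By a \emph{character} of $G_n$ we mean one of the functions
\[
\chi_{\ell,Q}(v,A)=\psi(\ell^Tv)\chi_Q(A),
\]
which form an orthonormal basis. Its \emph{degree} is $2\rk Q$ if $\ell$ lies in the column space of $Q$, and $2\rk Q+1$ otherwise. The degree of a product of characters is at most the sum of the degrees. Let $f^{[m]}$ be the part of $f$ of degree $m$, and put
\[
W_m(f)=\sum_{i\ge m}\|f^{[i]}\|_2^2.
\]
An $n\times k$ matrix $\iota$ induces a homomorphism $\iota_*:G_k\to G_n$, $(y,N)\mapsto(\iota y,\iota N\iota^T)$. For $\omega=(v,A)$ and $\gamma\in G_k$ we have
\begin{equation}\label{eq:restrict}
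\chi_{\ell,Q}(\omega\,\iota_*\gamma)=\chi_{\ell,Q}(\omega)\,\chi_{\iota^T(\ell+Qv),\,\iota^TQ\iota}(\gamma).
\end{equation}
Hence such a restriction does not increase degrees, and left translation preserves them.

Averaging $\chi_{\ell,Q}(\omega(x,0))$ over $x\in\F^n$ multiplies $\chi_{\ell,Q}(\omega)$ by the indicator of $Qv=-\ell$. This operator annihilates the characters of odd degree. It preserves the span of the characters of even degree with a given $Q$ of rank $r$, and has norm $p^{-r/2}$ there, since their images have disjoint supports. Thus every real function $f$ satisfies
\begin{equation}\label{eq:edges}
\EE_{\omega,x}f(\omega)f(\omega(x,0))\ge(\EE f)^2-\sum_{r\ge1}p^{-r/2}\|f^{[2r]}\|_2^2.
\end{equation}
The next lemma is proved in the appendix.

\begin{lemma}\label{lem:Ls}
If $|f|\le1$, then $\|f^{[2r]}\|_s\le C(p,r,s)$ for all $r,s\ge1$.
\end{lemma}

We now parametrize the characters of degree $2r$. Let $E$ be an $r$-dimensional space with a nondegenerate form $b$, alternating in case (A) and symmetric in case (S), and let $e\in E$. Elements of $E^n$ are columns with entries in $E$, on which matrices over $\F$ act from the left. For $\xi,x\in E^n$ put
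\[
\ip{\xi}{x}=\sum_ib(\xi_i,x_i),\qquad Q_\xi=(b(\xi_i,\xi_j))_{i,j},\qquad \chi_\xi(v,A)=\psi(\ip{\xi}{ve})\chi_{Q_\xi}(A).
\]
We call $\xi$ \emph{spanning} if its entries span $E$. In this case $\chi_\xi$ has degree $2r$, and otherwise its degree is smaller. Every character of degree $2r$ arises from one of finitely many pairs $(E,e)$. Note that
\begin{equation}\label{eq:polar}
\chi_{Q_{\xi+\zeta}}(A)=\chi_{Q_\xi}(A)\chi_{Q_\zeta}(A)\psi(\ip{\zeta}{A\xi}),\qquad\ip{\zeta}{A\xi}=\ip{\xi}{A\zeta}.
\end{equation}
For $h:E^n\to\mathbb C$ put $\hat h(\xi)=\EE_xh(x)\psi(-\ip\xi x)$ and
\[
\Theta_h(A)=\sum_\xi\hat h(\xi)\chi_{Q_\xi}(A),\qquad g_h(v,A)=\sum_\xi\hat h(\xi)\chi_\xi(v,A)=\Theta_{h(\cdot+ve)}(A).
\]
For a function $f$ on $G_n$, we define
\[
\varphi(x)=\sum_{\xi\text{ spanning}}\ip f{\chi_\xi}\,\psi(\ip\xi x),
\]
so that $\ip{f^{[2r]}}{g_h}=\ip\varphi h$. The proof of the following bound is also in the appendix.

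\begin{lemma}\label{lem:phi}
Let $|f|\le1$ and $r\ge1$. After replacing $f$ by a suitable left translate, we have $\|\varphi\|_s\le C(p,r,s)$ for all $s$ and all pairs $(E,e)$ with $\dim E=r$.
\end{lemma}

The complex conjugate of $\Theta_h$ is $\Theta_{\bar h}$, formed with $-b$ in place of $b$. So let $\mathbf E=E_1\perp\dots\perp E_m$, where each $E_i$ is $E$ with the form $b$ or $-b$, and let $\pr_i$ be the projections. For functions $h_1,\dots,h_m$ and a subspace $M\le\mathbf E$, put
\[
\Lambda(M)=\EE_{x\in M^n}\prod_ih_i(\pr_ix).
\]
For the totally isotropic subspaces $T\le\mathbf E$, define integers $m_T$ by requiring $\sum_{T\supseteq T_0}m_T=1$ for every totally isotropic $T_0$. Then $m_T=1$ if $T$ is maximal. For $\xi\in\mathbf E^n$, we have $Q_\xi=0$ exactly when the entries of $\xi$ span a totally isotropic subspace. Poisson summation over each $T^n$ therefore gives
\begin{equation}\label{eq:moments}
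\EE_A\prod_i\Theta_{h_i}(A)=\sum_Tm_T\,\Lambda(T^\perp).
\end{equation}
In particular, $\|g_h\|_4\le C\|h\|_\infty$.

Write $\Delta_yh(x)=h(x+y)\overline{h(x)}$. For subspaces $V_1,\dots,V_l$ of $E$, the \emph{box norm} is given by
\[
\|h\|_{V_1,\dots,V_l}^{2^l}=\EE_{x\in E^n}\ \EE_{y_1\in V_1^n,\dots,y_l\in V_l^n}\Delta_{y_1}\cdots\Delta_{y_l}h(x).
\]
It is at most $\|h\|_{2^l}$ and does not decrease when a subspace is made smaller. Suppose that $\pr_iM=E$, and that $M_1,\dots,M_l$ are subspaces of $M$ such that each $\pr_{i'}$ with $i'\ne i$ vanishes on one of them. If $|h_{i'}|\le1$ for $i'\ne i$, then $l$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
|\Lambda(M)|\le\|h_i\|_{\pr_iM_1,\dots,\pr_iM_l}.
\end{equation}

\section{Tilings and codes in polar spaces}\label{sec:tilings}

A \emph{$k$-tile} is a coset $t=\omega\,\iota_*(G_k)$, where $\iota$ has rank $k$. We regard $f|_t$ as the function $\gamma\mapsto f(\omega\,\iota_*\gamma)$ on $G_k$. The norms of its parts of each degree do not depend on the choice of $\omega$ and $\iota$. A \emph{$k$-tiling} is a nonnegative function $\tau$ on the $k$-tiles such that
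\[
\sum_{t\ni\omega}\tau(t)\le|G_k|/|G_n|\quad\text{for all }\omega\in G_n.
\]
Its \emph{mass} is $|\tau|=\sum_t\tau(t)\le1$. For $F\ge0$ we have $\sum_t\tau(t)\EE F|_t\le\EE F$. Put
\[
W_m(f,\tau)=\sum_t\tau(t)W_m(f|_t).
\]
The square root of this expression is a seminorm, and~\eqref{eq:restrict} gives $W_m(f,\tau)\le W_m(f)$. Tiling each tile of a tiling produces a new tiling. In particular, a $k$-tiling can be subdivided into a $k'$-tiling of the same mass for every $k'\le k$.

From now on $n$, the functions, and the tilings depend on a suppressed index. All limits are taken along a fixed nonprincipal ultrafilter on this index, with $n\to\infty$. A tiling is \emph{fine} if $k\to\infty$ and $|\tau|\to1$. By \emph{diagonalization} we mean letting a parameter, which was fixed before taking the limit, tend to infinity sufficiently slowly.

\begin{theorem}\label{thm:tiling}
Let $r_0\ge0$ and $|f|\le1$. Then there is a fine tiling $\tau$ such that
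\[
\lim\sum_t\tau(t)\|(f|_t)^{[2r]}\|_2^2=0\quad\text{for }r=1,\dots,r_0.
\]
\end{theorem}

We obtain this by induction from the following result, which is proved in Section~\ref{sec:reduction}.

\begin{proposition}\label{prop:step}
Let $r\ge1$ and assume Theorem~\ref{thm:tiling} for $r_0=r-1$. If $|f|\le1$ and $\lim\|f^{[2r]}\|_2>0$, then there is a fine tiling $\tau$ with $\lim W_{2r}(f,\tau)<\lim W_{2r}(f)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:tiling}]
The case $r_0=0$ is trivial. By induction, the conclusion of Proposition~\ref{prop:step} is available for all $r\le r_0$. Put $W=W_2+W_4+\dots+W_{2r_0}$. By diagonalization, some fine tiling $\tau$ minimizes $\lim W(f,\tau)$.

For a tile $t$, let $d_m(t)\ge0$ be the largest value of $W(f|_t)-W(f|_t,\tau')$ over all $m$-tilings $\tau'$ of $t$ of mass at least $1-1/m$. This is nonincreasing in $m$. Moreover $\lim\sum_t\tau(t)d_m(t)$ tends to $0$ as $m\to\infty$, since otherwise refining $\tau$ and diagonalizing would contradict minimality.

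Suppose that the limit in the theorem equals $2a>0$ for some $r\le r_0$. Then the tiles with $\|(f|_t)^{[2r]}\|_2^2\ge a$ have limiting mass at least $a$. For $i\ge1$ choose $m_i$ with $\lim\sum_t\tau(t)d_{m_i}(t)<a4^{-i}$. The tiles with $d_{m_i}(t)>2^{-i}$ have limiting mass less than $a2^{-i}$. By diagonalization, there is a sequence of tiles $t$ such that
\[
\lim\|(f|_t)^{[2r]}\|_2^2\ge a\quad\text{and}\quad\lim d_{m_i}(t)\le2^{-i}\text{ for all }i.
\]
But Proposition~\ref{prop:step}, applied to $f|_t$, gives $c>0$ with $\lim d_m(t)\ge c$ for all $m$. This is a contradiction.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Otherwise there is a sequence of counterexamples, with indicator functions $f$. Choose $r_0$ with $p^{-r_0/2}<\delta^2$, and take $\tau$ from Theorem~\ref{thm:tiling}. For each of its $k$-tiles, only $x=0$ contributes to the left-hand side of~\eqref{eq:edges} for $f|_t$. Hence
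\[
p^{-k}\ge(\EE f|_t)^2-\sum_{r=1}^{r_0}\|(f|_t)^{[2r]}\|_2^2-p^{-r_0/2}.
\]
Also $\sum_t\tau(t)\EE f|_t\ge\delta-(1-|\tau|)$. Summing with the weights $\tau(t)$, applying the Cauchy--Schwarz inequality, and taking the limit gives $0\ge\delta^2-p^{-r_0/2}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
First let $d=2$. Compose the map in Lemma~\ref{lem:embed} with a random isometry. Since the isometry group is transitive on $X$, the preimage of $Y$ has expected density $|Y|/|X|$. Theorem~\ref{thm:density} therefore gives $|Y|=o(|X|)$.

In general put $i=d/2-1$. A sphere of radius $i$ has at least $\bar q^{\,i(n-i)}$ vertices, and it induces a graph whose valency is independent of $n$~\cite[\S~9.4]{BCN}. So it contains a $2$-code of size at least $c\,\bar q^{\,in}$. The spheres around distinct members of $Y$ are disjoint and are not joined by an edge, because $2i+1<d$. This gives a $2$-code of size at least $c\,\bar q^{\,in}|Y|$, and the theorem follows from the case $d=2$.
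\end{proof}

\section{Reduction of the degree}\label{sec:reduction}

We now prove Proposition~\ref{prop:step}. After a left translation, we may assume the bounds in Lemma~\ref{lem:phi}. Choose $(E,e)$ with $\dim E=r$ such that $\lim\|\varphi\|_2>0$.

Call a function $g$ \emph{reducible} if $\lim W_{2r}(g,\tau)=0$ for some fine tiling $\tau$. By diagonalization, it is enough to find, for all fixed $k$ and $\alpha>0$, a $k$-tiling with $\lim|\tau|\ge1-\alpha$ and $\lim W_{2r}(g,\tau)\le\alpha$. We shall find $h$ such that
\begin{equation}\label{eq:goal}
\|g_h\|_2\text{ is bounded},\qquad\lim|\ip\varphi h|>0,\qquad g_h\text{ is reducible}.
\end{equation}
This suffices. Indeed, for the corresponding $\tau$ and a suitable small constant $z\in\mathbb C$,
\[
\lim W_{2r}(f,\tau)=\lim W_{2r}(f-zg_h,\tau)\le\lim W_{2r}(f-zg_h)<\lim W_{2r}(f).
\]

Let $R\le E$ be totally isotropic and put $D=E/R^\perp$, which is dual to $R$. The cosets of $(R^\perp)^n$ and the characters of $R^n$ are both indexed by $D^n$. Write $\varphi=\sum_{u,w\in D^n}\varphi_{u,w}$, where $\varphi_{u,w}$ is supported on the coset $u$ and
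\begin{equation}\label{eq:isotypic}
\varphi_{u,w}(x+y)=\psi(\ip wy)\varphi_{u,w}(x)\quad\text{for }y\in R^n.
\end{equation}
Let $P(u,w)$ be the mean of $|\varphi_{u,w}|^2$ on this coset. Then
\begin{equation}\label{eq:Rnorm}
\|\varphi\|_{R,R^\perp}^4=\EE_u\sum_wP(u,w)^2.
\end{equation}
If $V\cap V^\perp=R$, then $\|\varphi\|_{V,V^\perp}\le\|\varphi\|_{R,R^\perp}$. To see this, expand $\|\varphi\|_{V,V^\perp}^4$. Only the terms with four equal indices $(u,w)$ survive. On its coset, $|\varphi_{u,w}|$ is a function on $(V/R)^n\times(V^\perp/R)^n$, so that the Cauchy--Schwarz inequality bounds each such term by $P(u,w)^2$.

Hence one of the following cases occurs:
\begin{enumerate}[(C1)]
\item $\lim\|\varphi\|_{V,V^\perp}>0$ for a nondegenerate subspace $0\ne V\ne E$;
\item $\lim\|\varphi\|_{E,E,E}>0$;
\item $\lim\|\varphi\|_{R,R^\perp}>0$ for a totally isotropic subspace $R\ne0$;
\item $\lim\|\varphi\|_{E,E,E}=0$, and $\lim\|\varphi\|_{V,V^\perp}=0$ for all subspaces $0\ne V\ne E$.
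\end{enumerate}

For a map $w$ from a subset $\cU$ of an $\F$-space to an $\F$-space, let $\cE(w)$ be the probability that a random solution of $u_1+u_2=u_3+u_4$ lies in $\cU^4$ and satisfies $w(u_1)+w(u_2)=w(u_3)+w(u_4)$. We use the following known results, in which $c>0$ depends only on $p$ and $\alpha$.
\begin{enumerate}[(I)]
\item If $\cE(w)\ge\alpha$, then $w$ agrees with an affine map on a set of density at least $c$. This is a standard consequence of the Balog--Szemer\'edi--Gowers theorem and Ruzsa's theorem (see~\cite{TV,GT,Sam}).
\item If $|h|\le1$ and $\|h\|_{E,E,E}\ge\alpha$, then $|\ip h{\psi(P)}|\ge c$ for a polynomial $P$ of degree at most $2$. This is the inverse theorem for the $U^3$ norm, due to Green and Tao~\cite{GT} for odd $p$ and to Samorodnitsky~\cite{Sam} for $p=2$.
\end{enumerate}

The tilings come from two lemmas, both proved in the appendix. In what follows $k$ is fixed, $\omega=(v,A)$ is uniformly random, and $\iota,\iota'$ are independent uniformly random $n\times k$ matrices of rank $k$. We write $\iota^+=(v,\iota)$, which is an $n\times(k+1)$ matrix.

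\begin{lemma}\label{lem:pencil}
Let $D$ be a fixed $\F$-space and let $L:D^n\to D^n$ be linear. There are $k$-tilings with $|\tau|\to1$ such that, for each tile $\omega\,\iota_*(G_k)$ that is used,
\begin{enumerate}[(a)]
\item $\iota D^k$ is contained in the image of $1-AL$, and
\item $\iota^TLz=0$ whenever $z-ALz\in\iota^+D^{k+1}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:tilt}
Let $H(\omega,\iota)$ take values in a fixed finite-dimensional real vector space. Suppose that $H(\omega\,\iota_*\gamma,\iota)=\theta_\gamma H(\omega,\iota)$ for $\gamma\in G_k$, where the $\theta_\gamma$ generate a fixed finite linear group. Let $\pi$ be a linear map such that $\pi H(\omega,\iota)$ does not depend on $\iota$, and let $\cO$ be an invariant open set. Assume that
\begin{enumerate}[(a)]
\item $(H(\omega,\iota),H(\omega,\iota'))$ converges in distribution to a pair $(H,H')$, where $H$ and $H'$ have law $\mu$ and are conditionally independent given $\pi H=\pi H'$;
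\item for each $\alpha>0$ there is an invariant probability measure $\mu'$, absolutely continuous with respect to $\mu$, with $\pi_*\mu'=\pi_*\mu$ and $\mu'(\cO)>1-\alpha$.
\end{enumerate}
Then there are $k$-tilings with $|\tau|\to1$ that use only tiles with $H(\omega,\iota)\in\cO$.
\end{lemma}

To describe $g_h$ on a tile, let $\eta=(\eta_0,\eta')$ and $a=(a_0,a')$ range over $E\times E^k$, and put
\begin{equation}\label{eq:H}
c(\eta)=\sum_{(\iota^+)^T\xi=\eta}\hat h(\xi)\chi_{Q_\xi}(A),\qquad H(a)=\sum_\eta c(\eta)\psi(\ip\eta a)=\Theta_{h(\cdot+\iota^+a)}(A).
\end{equation}
We have $g_h(\omega)=H(e,0)$. Replacing $\omega$ by $\omega\,\iota_*(y,N)$ replaces $c$ by the function $\tilde c$ given by
\begin{equation}\label{eq:move}
\tilde c(\eta_0+y^T\eta',\eta')=\psi\big(b(y^T\eta',\eta_0)\big)\chi_{Q_{\eta'}}(N)\,c(\eta_0,\eta').
\end{equation}
In particular, $g_h$ is constant on the tile if $c$ is supported on $\eta'=0$.

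\begin{proof}[Proof of \eqref{eq:goal} in case \textup{(C1)}]
Here $E=V\perp V^\perp$. In the four-fold average defining the box norm, truncate three factors and fix the corner opposite to the fourth. This gives bounded functions $h'$ on $V^n$ and $h''$ on $(V^\perp)^n$ such that $h=h'\otimes h''$ satisfies $\lim|\ip\varphi h|>0$. We have $g_h=g'g''$, where $g'=g_{h'}$ and $g''=g_{h''}$ are bounded in $L^4$ and have degrees at most $2r'$ and $2r-2r'$, with $r'=\dim V<r$.

The function $g'$ is arbitrarily close in $L^2$ to bounded functions. Applying Theorem~\ref{thm:tiling} to these and diagonalizing, we obtain a fine tiling $\tau$ with $\lim W_{2r'}(g',\tau)=0$. Subdivide it into $k$-tiles. On each of them
\[
W_{2r}(g_h|_t)\le\big\|(g'|_t)^{[2r']}\,g''|_t\big\|_2^2\le|G_k|\,W_{2r'}(g'|_t)\,\big\|g''|_t\big\|_2^2.
\]
Discarding the tiles on which $g''$ has norm greater than $B$ costs mass $O(B^{-2})$. Hence $g_h$ is reducible.
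\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} in case \textup{(C2)}]
Let $\alpha=\lim\|\varphi\|_{E,E,E}$, and choose a bounded function $\varphi_1$ with $\|\varphi-\varphi_1\|_8\le\alpha/4$. By (II) and the usual energy increment, there is a $\sigma$-algebra $\mathcal F$, generated by boundedly many polynomials of degree at most $2$, with $\|\varphi_1-\EE(\varphi_1|\mathcal F)\|_{E,E,E}\le\alpha/4$. Hence $\lim\|\EE(\varphi|\mathcal F)\|_8\ge\alpha/4$. Since $\|\varphi\|_{16}$ is bounded, also $\lim\|\EE(\varphi|\mathcal F)\|_1>0$. Thus $\varphi$ correlates with an atom of $\mathcal F$, and so $\lim|\ip\varphi h|>0$ for some $h=\psi(P)$ with $\deg P\le2$.

There is a linear map $L:E^n\to E^n$ such that $h(x+z)$ is a multiple of $\psi(\ip{Lz}x)h(x)$ for each $z$. Put $s(\xi)=\hat h(\xi)\chi_{Q_\xi}(A)$. By~\eqref{eq:polar},
\[
s(\xi-Lz)=\kappa(z)\psi(\ip\xi{z-ALz})s(\xi)
\]
with $|\kappa(z)|=1$. Take a tile from Lemma~\ref{lem:pencil}. For every $a''\in E^k$ there is $z$ with $z-ALz=\iota a''$ and $\iota^TLz=0$. Substituting $\xi-Lz$ for $\xi$ in~\eqref{eq:H} gives
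\[
H(a_0,a')=\kappa(z)\psi(-b(v^TLz,a_0))\,H(a_0,a'+a'').
\]
So for each $a_0$, the function $H(a_0,\cdot)$ is a multiple of a character of $E^k$. Therefore at most $|E|$ values of $\eta'$ occur in the support of $c$. The vectors $y\in\F^k$ with $y^T\eta'=0$ for all these values form a subspace of codimension at most $r|E|$. By~\eqref{eq:move}, $g_h$ is constant on all subtiles in the direction of this subspace. Since $k$ is arbitrary, $g_h$ is reducible.
\end{proof}

In case (C3), choose $R$ minimal and put $j=\dim R$. By~\eqref{eq:Rnorm} and the moment bounds for $\varphi$, there are a set $\cU\subseteq D^n$ of density at least $c$ and a map $w:\cU\to D^n$ such that, for $u\in\cU$, we have $P(u,w(u))\ge c$ and the mean of $|\varphi|^4$ on the coset $u$ is at most $C$. We may replace $\cU$ by any subset of positive limiting density. So we assume that its elements are spanning and lie in distinct orbits of $GL(D)$.

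For $R'\le R$, let $u|_{R'}$ be the image of $u$ in $(E/R'^\perp)^n$. The analog of $P$ for $R'$ is obtained from $P$ by summing over the $w$ with a given image and averaging over the $u$ with a given image. Hence~\eqref{eq:Rnorm} and the minimality of $R$ show that
\begin{equation}\label{eq:spread}
\lim\ \EE_{u''}\ \max_{w'}\ \Pr\big(u\in\cU,\ w(u)|_{R'}=w'\ \big|\ u|_{R''}=u''\big)=0
\end{equation}
whenever $0\ne R''=R'\ne R$.

Suppose in addition that $\lim\cE(w)=0$. Then~\eqref{eq:spread} holds for all $R''\le R'\le R$ with $R'\ne0$ and $R''\ne R$. This follows from the previous case unless $R''=0$ and $R'=R$, and then it holds because every level set of $w$ has density at most $\cE(w)^{1/4}$.

For $\eta,z\in D^{k+1}$, let $J(\eta,z)$ be the number of $u\in\cU$ with
\begin{equation}\label{eq:label}
(\iota^+)^Tw(u)=\eta\quad\text{and}\quad u-Aw(u)=\iota^+z.
\end{equation}
We call $(\eta,z)$ a \emph{label} of $u$. The following lemma is proved in the appendix.

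\begin{lemma}\label{lem:poisson}
Suppose that $\lim\cE(w)=0$. There is a function $\lambda:D\otimes D\to[0,\infty)$ such that, for every $k$, the $J(\eta,z)$ converge jointly in distribution to independent Poisson variables with means $p^{-j(k+1)}\lambda\big(\sum_{s=0}^k\eta_s\otimes z_s\big)$.
\end{lemma}

\begin{proof}[Proof of \eqref{eq:goal} in case \textup{(C3)}]
Put $h=\sum_{u\in\cU}h_u$, where $h_u=\varphi_{u,w(u)}/|\varphi_{u,w(u)}|$ and $0/0=0$. Then $|h|\le1$. By H\"older's inequality, $|\varphi_{u,w(u)}|$ has mean at least $c$ on its coset, so that $\lim\ip\varphi h>0$. This remains true if $\cU$ is shrunk as above.

By~\eqref{eq:isotypic}, $\hat h_u$ is supported on the $\xi$ with image $w(u)$ in $D^n$. Also $\hat h_u(\xi+\zeta)=\psi(-\ip\zeta u)\hat h_u(\xi)$ for $\zeta\in R^n$. Summing over $\zeta$ and using~\eqref{eq:polar}, we find that $g_{h_u}(v,A)=0$ unless $u=Aw(u)+v\bar e$, where $\bar e$ is the image of $e$ in $D$. Hence $g_{h_u}$ vanishes on the whole tile $\omega\,\iota_*(G_k)$ unless $u$ has a label. If $\iota^Tw(u)=0$, then $\iota^T\xi$ has entries in $R^\perp\ne E$ for all $\xi$ in the support of $\hat h_u$, so that $g_{h_u}$ has degree less than $2r$ on the tile. It therefore suffices to find tilings in which
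\begin{equation}\label{eq:flat}
\iota^Tw(u)=0\quad\text{for every $u\in\cU$ that has a label.}
\end{equation}

First suppose that $\lim\cE(w)>0$. By (I) we may assume that $w(u)=Lu+w_0$ with $L$ linear. On a tile from Lemma~\ref{lem:pencil}, part (b) shows that $\iota^Tw(u)$ is the same for all $u$ that have a label. An element with a label for a subtile has a label for the tile. So subdividing along a subspace of codimension $j$ gives~\eqref{eq:flat}.

Now suppose that $\lim\cE(w)=0$. We apply Lemma~\ref{lem:tilt} to the array $J$. Write $\eta=(\eta_0,\eta')$ and $z=(z_0,z')$. Replacing $\omega$ by $\omega\,\iota_*(y,N)$ permutes the labels by an invertible affine substitution that fixes $\eta'$. When $\eta'=0$, it fixes $\eta_0$ and $z_0$ and translates $z'$. Put
\[
\pi J(\eta_0,z_0)=\sum_{\eta'}J\big((\eta_0,\eta'),(z_0,0)\big),
\]
which does not depend on $\iota$.

To check (a), apply Lemma~\ref{lem:poisson} to $(v,\iota,\iota')$, with labels $((\eta_0,\eta',\eta''),(z_0,z',z''))$. The array for $\iota$ counts the labels with $z''=0$, and the array for $\iota'$ counts those with $z'=0$. For the common labels, the mean does not depend on $(\eta',\eta'')$. So, given $\pi J$, their marks $\eta'$ and $\eta''$ are independent and uniform. This gives conditional independence.

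For (b), let $\mu'$ be the law of independent Poisson variables with mean $p^{-j}\lambda(\eta_0\otimes z_0)$ if $\eta'=0$ and mean $0$ otherwise. This law is invariant, it is absolutely continuous with respect to $\mu$, and $\pi_*\mu'=\pi_*\mu$. It is concentrated on the open set $\cO$ defined by $|J(\eta,z)|<1/2$ for all $\eta'\ne0$. Lemma~\ref{lem:tilt} now gives~\eqref{eq:flat}.
\end{proof}

In case (C4), let $h$ agree with $\varphi$ on the spanning elements of $E^n$ and vanish elsewhere. Then $\lim\|h-\varphi\|_8=0$. So $h$ also satisfies (C4), and $\lim\ip\varphi h>0$. In particular $\lim\|h\|_{E,E}=\lim\EE h=0$.

\begin{lemma}\label{lem:matching}
Let each of $h_1,\dots,h_m$ be $h$ or $\bar h$, and let $M\le\mathbf E$ satisfy $M^\perp\le M$. Then $\lim\Lambda(M)=0$ unless, for some perfect matching of $\{1,\dots,m\}$, the space $M$ is the direct sum of graphs of linear isomorphisms $E_i\to E_{i'}$, one for each pair $\{i,i'\}$.
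\end{lemma}

\begin{proof}
Suppose that $\lim\Lambda(M)\ne0$. Then every $\pr_i$ maps $M$ onto $E$, by the definition of $h$. Since all moments of $h$ are bounded, truncation shows that we may still use~\eqref{eq:CS} to conclude that $\Lambda(M)\to0$.

Fix $i$. For a set $I\ni i$, let $V(I)$ be the image under $\pr_i$ of the vectors in $M$ that are supported on $I$. Let $I^*$ consist of $i$ and the complement of $I$. Then $V(I)^\perp\le V(I^*)$. Indeed, a vector of $E_i$ orthogonal to $V(I)$ agrees on $I$ with a vector of $M^\perp\le M$.

If $V(I)$ and $V(I^*)$ are both nonzero, then~\eqref{eq:CS} gives a bound by $\|h\|_{E,E}$, or by $\|h\|_{V,V^\perp}$ with $0\ne V\ne E$, which is impossible. So one of them is $0$ and the other is $E$. Moreover $V(\{i\})=0$, since otherwise $\Lambda(M)$ has the factor $\EE h_i$.

Take a minimal set $I$ with $V(I)=E$, and let $i'\in I\setminus\{i\}$. Then $V(I^*\cup\{i'\})=E$. If $V(\{i,i'\})=0$, then $V(\{i,i'\}^*)=E$ as well. No index other than $i$ lies in all three of these sets, so~\eqref{eq:CS} gives a bound by $\|h\|_{E,E,E}$, which is impossible. Hence $V(\{i,i'\})=E$ and $V(\{i,i'\}^*)=0$.

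The second equation shows that on $M$ the coordinate $i$ is a linear function of the coordinate $i'$. This function is onto, and hence an isomorphism. The first equation shows that its graph is a direct summand of $M$. As $i$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} in case \textup{(C4)}]
We apply Lemma~\ref{lem:tilt} to the array $H$ in~\eqref{eq:H}, with $\theta_\gamma$ given by~\eqref{eq:move} and $\pi H=(H(a_0,0))_{a_0}$. To find the limiting law, we may let $\iota^+$ be uniform among all matrices.

Consider a product of $m$ factors $H(a^{(i)})$ or $\overline{H(a^{(i)})}$. The points $a^{(i)}$ together form an element of $\mathbf E^{k+1}$. Let $M_0\le\mathbf E$ be the span of its entries. By~\eqref{eq:moments}, the expectation of the product is
\[
\sum_Tm_T\,\Lambda(T^\perp+M_0).
\]
By Lemma~\ref{lem:matching}, a term can have a nonzero limit only if $T^\perp+M_0$ is a direct sum of graphs. Comparing dimensions, we then have $T=T^\perp\supseteq M_0$ and $m_T=1$. Thus every moment converges to the sum, over all perfect matchings, of products of the corresponding second moments. By Wick's formula, $H$ converges to a centered Gaussian vector. Its covariances are
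\begin{equation}\label{eq:cov}
\EE H(a)\overline{H(\tilde a)}=\sum_{\sigma:\ \sigma a=\tilde a}\rho_\sigma,\qquad\EE H(a)H(\tilde a)=\sum_{\sigma:\ \sigma a=\tilde a}\rho'_\sigma,
\end{equation}
where $\sigma$ ranges over the isometries of $E$ in the first sum and over the isometries from $(E,b)$ to $(E,-b)$ in the second. The constants $\rho_\sigma$ and $\rho'_\sigma$ do not depend on $k$. In particular, $\|g_h\|_2$ is bounded.

Apply this to $(v,\iota,\iota')$. By~\eqref{eq:cov}, the three families $H(a_0,0,0)$, $H(a_0,a',0)$ with $a'\ne0$, and $H(a_0,0,a'')$ with $a''\ne0$ are independent in the limit. This proves (a).

For (b), let $Z(a_0,a')=Z_0(a_0)$, where $Z_0$ is an independent copy of $\pi H$. For $0<\beta<1$, let $\mu'$ be the law of
\[
\beta H+\sqrt{1-\beta^2}\,Z.
\]
Then $\pi_*\mu'=\pi_*\mu$. The coefficients $c(\eta)$ of $Z$ are supported on $\eta'=0$. So $Z$ is fixed by every $\theta_\gamma$, and $\mu'$ is invariant.

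Let $H^\circ$ be obtained from $H$ by averaging over $a'$. By~\eqref{eq:cov}, the covariances of $H^\circ(a)$ with $H(\tilde a)$ are $p^{-kr}$ times those of $H(a_0,0)$ with $H(\tilde a_0,0)$. Hence $H^\circ$ is independent of $H-H^\circ$ and has the law of $p^{-kr/2}Z$. So the Gaussian measures $\mu$ and $\mu'$ have the same support and are equivalent.

Finally, fix $\alpha>0$ and let $\cO$ be defined by $\sum_{\eta'\ne0}|c(\eta)|<\alpha$. Then $\mu'(\cO)\to1$ as $\beta\to0$. On a tile with $H\in\cO$, the function $g_h$ differs from a constant by less than $\alpha$. So Lemma~\ref{lem:tilt} shows that $g_h$ is reducible.
\end{proof}

This completes the proof of Proposition~\ref{prop:step}.

\appendix
\section{Moment bounds and constructions of tilings}

\begin{proof}[Proof of Lemma~\ref{lem:Ls}]
The operator $\mathcal Rf(v,A)=\EE_{x,z}f(v,A+x\circ z)$ is a contraction in every $L^s$ and multiplies $\chi_{\ell,Q}$ by $p^{-\rk Q}$. Let $f_r$ be the part of $f$ with $\rk Q=r$. For $m\ge r$ put
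\[
F_m=\prod_{0\le i\le m,\ i\ne r}\frac{\mathcal R-p^{-i}}{p^{-r}-p^{-i}}\,f.
\]
Each denominator has absolute value at least $p^{-r}/2$, so $\|F_m\|_\infty\le C^m$. The product fixes the characters of rank $r$, annihilates the others of rank at most $m$, and multiplies the remaining ones by at most $C^mp^{-m^2/2}$ in absolute value. Hence $\|F_m-f_r\|_2\le C^mp^{-m^2/2}$.

For $s\ge2$, interpolation gives $\|F_{m+1}-F_m\|_s\le C^mp^{-m^2/s}$, which is summable. So $\|f_r\|_s$ is bounded. The contraction $\mathcal R'f(v,A)=\EE_{x,z,t}f(v+tz,A+x\circ z)$, with $t\in\F$, multiplies the characters of degree $2r$ by $p^{-r}$ and those of degree $2r+1$ by $p^{-r-1}$. Thus $f^{[2r]}=(p^{r+1}\mathcal R'-1)f_r/(p-1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phi}]
Fix $(E,e)$ and $x\in E^n$. Write $x=\iota_0a$, where the entries of $a\in E^r$ form a basis of $E$ and $\iota_0$ is an $n\times r$ matrix. Let $\iota=(\iota_0,\iota_1)$, where $\iota_1$ is a uniformly random $n\times r$ matrix. For a character $\chi'$ of $G_{2r}$, put
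\[
\sigma(\chi')=\sum_\eta\psi(\ip\eta{(a,0)}),
\]
summed over the $\eta\in E^{2r}$ with $\chi_\eta=\chi'$ whose last $r$ entries span $E$.

Let $\chi=\chi_{\ell,Q}$ have degree $2r$. If $\iota_1^TQ\iota_1$ is singular, then $\sigma(\chi\circ\iota_*)=0$. Otherwise $\xi\mapsto\iota^T\xi$ is a bijection from the solutions of $\chi_\xi=\chi$ to the solutions of $\chi_\eta=\chi\circ\iota_*$, and so
\[
\sigma(\chi\circ\iota_*)=\sum_{\chi_\xi=\chi}\psi(\ip\xi x).
\]
The second case has probability $c_r=\prod_{i=1}^r(1-p^{-i})$. Expand $\sigma(\chi')=\sum_{\gamma\in G_{2r}}s(\gamma)\chi'(\gamma)$, where $s$ does not depend on $n$. For the left translate of $f$ by $\omega$ we obtain
\[
\varphi(x)=c_r^{-1}\EE_{\iota_1}\sum_\gamma s(\gamma)f^{[2r]}(\omega\,\iota_*\gamma).
\]
By Lemma~\ref{lem:Ls}, every moment of $\varphi(x)$ over $\omega$ is bounded uniformly in $x$. Markov's inequality, with summable failure probabilities, gives one $\omega$ that works for all integer exponents and all pairs $(E,e)$.
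\end{proof}

Both tiling lemmas rest on the following observation.

\begin{lemma}\label{lem:weight}
Let $\varrho(\omega,\iota)\ge0$ be unchanged when $\omega$ is replaced by $\omega\,\iota_*\gamma$, and put $\bar\varrho(\omega)=\EE_\iota\varrho(\omega,\iota)$. Then there is a $k$-tiling of mass at least $1-(|G_k|+1)\EE|\bar\varrho-1|$ that uses only tiles with $\varrho>0$.
\end{lemma}

\begin{proof}
Obtain $\varrho'$ by dividing $\varrho$ by the largest of $1$ and the values of $\bar\varrho$ on the tile. Let $\tau(t)$ be the expectation of $\varrho'$ times the indicator of $\omega\,\iota_*(G_k)=t$. This is a tiling, since $\varrho'$ is invariant and $\EE_\iota\varrho'\le1$. Moreover
\[
\EE(\varrho-\varrho')\le|G_k|\EE\big[\bar\varrho\,(1-1/\bar\varrho)^+\big]=|G_k|\EE(\bar\varrho-1)^+.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tilt}]
Choose a bounded continuous function $F\ge0$ that vanishes outside $\cO$ and is within $\alpha$ of $d\mu'/d\mu$ in $L^1(\mu)$. After averaging over the finite group, $F$ is invariant. Since $\pi_*\mu'=\pi_*\mu$, the function $F_0=\EE(F(H)\mid\pi H)$ is within $\alpha$ of $1$ in $L^1$. Choose a bounded continuous function $F_1$ of $\pi H$ with $\|F_1-F_0\|_2\le\alpha$, and put $\varrho(\omega,\iota)=F(H(\omega,\iota))$. By (a),
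\[
\lim\EE(\bar\varrho-F_1)^2=\EE\big[(F(H)-F_1)(F(H')-F_1)\big]=\|F_0-F_1\|_2^2\le\alpha^2.
\]
Hence $\lim\EE|\bar\varrho-1|\le3\alpha$. Apply Lemma~\ref{lem:weight} and diagonalize.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pencil}]
Put $j=\dim D$ and choose a basis of $D$, so that an element of $D^n$ has $j$ components in $\F^n$. It is orthogonal to a subspace of $\F^n$ if all its components are. Write $K=\im\iota$.

\emph{Making the system invertible.} There are $O(p^{n\rho})$ elements $z$ whose components span a $\rho$-space. For each of them, $z=ALz$ is impossible unless the components of $Lz$ span at least a $\rho$-space, and so it has probability $O(p^{-n\rho})$. Thus $\EE|\ker(1-AL)|\le C$.

Fix $\alpha>0$. By averaging, there is a subspace $V\le\F^n$ of bounded dimension such that, with probability at least $1-\alpha$, no nonzero element of $L(\ker(1-AL))$ or of the annihilator of $\im(1-AL)$ is orthogonal to $V$. For such $A$ there is a map $P=\sum_ia_ib_i^T$, with $a_i,b_i\in V\otimes D$, for which
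\[
\Gamma=1-(A+P)L
\]
is invertible: let the $a_i$ give a basis of the cokernel, and let the $b_i^TL$ give a basis of the dual of the kernel. Whenever such a map $P$ exists, take the first one in a fixed order and put $\Phi=L\Gamma^{-1}$. In what follows we consider only these $\omega$.

\emph{Good tiles.} The map $\Phi$ consists of $j^2$ blocks of size $n\times n$. Let $\cB$ be the family of linear combinations of the blocks and their transposes, indexed by their coefficients. Consider the ranks of the matrices $B\in\cB$ and of the quadratic forms $x^TBx$. Here the rank of a quadratic form is the codimension of its radical, the space of translations that preserve it.

These are boundedly many random variables. So we can choose $\rho\to\infty$ so slowly that the probability of a rank in $[m,\rho^2]$ has a limit that tends to $0$ as $m\to\infty$. Call a matrix or quadratic form \emph{small} if its rank is less than $\rho$. Call $\omega$ \emph{regular} if no rank lies in $[\rho,\rho^2]$. Irregular points have probability $o(1)$.

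Let $Z=Z(\omega)$ be the span of the spaces $B(V+\F v)$ for all $B\in\cB$, the column spaces of the small matrices, and the orthogonal complements of the radicals of the small quadratic forms. Then $\dim Z=O(\rho)$, and $\dim Z$ is bounded in probability. Call $(\omega,\iota)$ \emph{good} if $K\perp Z$ and $\iota^TB\iota=0$ for all $B\in\cB$.

For a good pair, $\Phi$ maps $K\otimes D$ to elements orthogonal to $K+V+\F v$, and it maps $(K+V+\F v)\otimes D$ to elements orthogonal to $K$. If $x\in K\otimes D$ and $z=\Gamma^{-1}x$, then $PLz=0$, which gives (a). If $z-ALz\in(K+\F v)\otimes D$, then $\Gamma z\in(K+V+\F v)\otimes D$, so that $Lz=\Phi\Gamma z$ is orthogonal to $K$. This gives (b).

For regular $\omega$, expand the condition $\iota^TB\iota=0$ in characters. Each phase is a sum of bilinear forms in pairs of columns of $\iota$ and quadratic forms in single columns, all coming from $\cB$. If these forms are all small, the phase vanishes for $K\perp Z$. Otherwise its exponential has mean $o(1)$. So the probability that $(\omega,\iota)$ is good is
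\[
\kappa(\omega)+o(1),\qquad\kappa(\omega)=\vartheta\,p^{-k\dim Z},
\]
where $\vartheta\ge c$ depends only on which members of the family are small.

Put $Z_K=\sum_{B\in\cB}BK$. An element of $Z_K$ has the form $\sum_sB_sx_s$, where the $x_s$ are the columns of $\iota$. Given $K\perp Z$, it is zero if all $B_s$ are small, and otherwise it lies in $Z$ with probability $o(1)$. Call a pair \emph{exceptional} if $\omega$ is irregular, or if $K\perp Z$ and $Z_K\cap Z\ne0$. Exceptional pairs have probability $o(1)$, and so do tiles that contain one.

\emph{Invariance.} Let $(\omega,\iota)$ be good, let its tile contain no exceptional pair, and put $\omega'=\omega\,\iota_*(y,N)$. Then $A$ changes by $\Delta=(\iota y)\circ v+\iota N\iota^T$. This map has its image in $(K+\F v)\otimes D$, it sends elements orthogonal to $K$ into $K\otimes D$, and it annihilates elements orthogonal to $K+\F v$. Hence $(\Delta\Phi)^3=0$. With the same $P$, the map $\Gamma'=(1-\Delta\Phi)\Gamma$ is invertible, and
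\[
\Phi'=\Phi+\Phi\Delta\Phi+\Phi\Delta\Phi\Delta\Phi.
\]
Regarded as bilinear forms, the blocks of $\Phi'$ and $\Phi$ agree on $V\times V$, and they agree whenever one argument lies in $K$. Another map $\tilde P$ is admissible exactly when $1-(\tilde P-P)\Phi$ is invertible, which depends only on the restriction to $V\times V$. So the same $P$ is chosen at $\omega'$. Also $Z_K$ is unchanged.

The blocks of $\Phi'-\Phi$ have bounded rank, with row and column spaces in $Z+Z_K$. Hence the same members of the family are small at $\omega$ and at $\omega'$, and $Z(\omega')\le Z+Z_K$. Since $K\perp Z+Z_K$, the pair $(\omega',\iota)$ is good. By symmetry $Z(\omega')+Z_K=Z+Z_K$. Both sums are direct, so $\dim Z(\omega')=\dim Z$ and $\kappa(\omega')=\kappa(\omega)$.

Now fix $m$. Put $\varrho=1/\kappa(\omega)$ for the good pairs with $\dim Z\le m$ whose tile contains no exceptional pair, and $\varrho=0$ otherwise. This weight is bounded and invariant. Up to $o(1)$ in $L^1$, its average $\bar\varrho$ is the indicator of the event that $P$ exists and $\dim Z\le m$. Apply Lemma~\ref{lem:weight}, let $m\to\infty$ and $\alpha\to0$, and diagonalize.
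\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poisson}]
We may assume that $\iota^+$ has full rank, so that each $u$ has at most one label. Fix labels $(\eta^{(i)},z^{(i)})$ for $i=1,\dots,m$. By the method of factorial moments, it suffices to show that the expected number of tuples of distinct $u^{(1)},\dots,u^{(m)}\in\cU$ with these labels tends to the product of the claimed means. Put $w^{(i)}=w(u^{(i)})$. Choose a basis of $D$, and index the $mj$ components of the $u^{(i)}$, $w^{(i)}$, $\eta^{(i)}$, $z^{(i)}$ as $u_a$, $w_a$, $\eta_a$, $z_a$. The second condition in~\eqref{eq:label} reads
\[
Aw_a=u_a-\iota^+z_a\quad\text{for all }a.
\]

\emph{Dependent tuples.} Suppose that the $w_a$ have a space of linear relations $\Omega\le R^m$ of dimension $s>0$. The equations above have probability $O(p^{-n(mj-s)})$, and they are unsolvable unless the vectors $u_a-\iota^+z_a$ satisfy $\Omega$. For each $\iota^+$ there are $p^{n(mj-s)}$ such tuples. For an upper bound we may take $\iota^+$ uniform among all matrices. A random such tuple $(u^{(i)})$ is then uniform among the solutions of a subspace $\Omega_1\le\Omega$. So it is enough to prove the following claim: for such a random tuple, the probability that the $u^{(i)}$ are distinct elements of $\cU$ and that the $w^{(i)}$ satisfy $\Omega$ tends to $0$.

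Let $I$ be a minimal support of a nonzero element of $\Omega$, and keep only the indices in $I$ and the relations supported on $I$. The projection of $\Omega$ to each coordinate $i\in I$ is now injective. Fix $i$, and let $R''\le R'$ be the images of $\Omega_1$ and $\Omega$. We may assume that $u^{(i)}$ is uniform, since otherwise it is never spanning. Given the other $u^{(i')}$, it is uniform subject to a prescribed value of $u^{(i)}|_{R''}$, and $w^{(i)}|_{R'}$ is required to take a prescribed value. If $R''\ne R$, the claim follows from~\eqref{eq:spread}.

If $R''=R$, the relations are
\[
\sum_{i\in I}\sigma_iu^{(i)}=0,\qquad\sum_{i\in I}\sigma_iw^{(i)}=0,
\]
with $\sigma_i\in GL(D)$. The choice of $\cU$ excludes $|I|\le2$. For $|I|\ge3$, fix all but three of the variables. The Cauchy--Schwarz inequality bounds the probability by $\cE(w)^{1/2}$. This proves the claim. The case $\Omega_1=0$ also shows that dependent tuples form a proportion $o(1)$ of all tuples.

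\emph{Independent tuples.} If the $w_a$ are independent, the first condition in~\eqref{eq:label} holds for all $i$ with probability $p^{-mj(k+1)}+o(1)$. The solutions of $\sum_a\zeta_a\circ w_a=0$ are $\zeta_a=\sum_bc_{ab}w_b$, where the matrix $c$ satisfies $c^T=-\varepsilon c$. Expanding the second condition in characters, we find that the contribution of these tuples is
\[
p^{-mj(k+1)}\sum_{c^T=-\varepsilon c}\ \EE_{u^{(1)},\dots,u^{(m)}}\ \prod_i1_{\cU}(u^{(i)})\ \psi\Big(\sum_{a,b}c_{ab}(\eta_b^Tz_a-w_b^Tu_a)\Big)+o(1).
\]
The sum over the block diagonal matrices $c$ factors over $i$. The limit of the $i$th factor is a nonnegative function of the numbers $\eta_b^Tz_a$ belonging to the $i$th label, and we take this function as $\lambda$. It remains to show that the other terms tend to $0$.

Suppose that the block of $c$ in position $(i,i')$, with $i\ne i'$, has rank $s>0$, and fix all other variables. The part of the phase that involves both remaining variables is $\sum c_{ab}(\varepsilon w_a^Tu_b-w_b^Tu_a)$. It is a nondegenerate pairing of the images of $(u^{(i)},w^{(i)})$ and $(u^{(i')},w^{(i')})$ in a space of size $p^{2ns}$, obtained by restriction to $s$-dimensional subspaces of $R$. So the term has the form $\sum_x\nu(x)\hat\nu'(x)$. Here the hat denotes the unnormalized Fourier transform, and $|\nu|$ and $|\nu'|$ are bounded by the images of the measure $p^{-nj}1_{\cU}$.

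If $s<j$, then~\eqref{eq:spread} gives $\|\nu\|_{\ell^2},\|\nu'\|_{\ell^2}=o(p^{-ns/2})$. By Parseval's identity, the term is $o(1)$. If $s=j$, then
\[
\|\nu\|_{\ell^{4/3}}\le p^{-nj/4}\quad\text{and}\quad\|\hat\nu'\|_{\ell^4}^4\le p^{nj}\cE(w).
\]
By H\"older's inequality, the term is at most $\cE(w)^{1/4}=o(1)$.
\end{proof}

\end{document}
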